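\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Ch}{\mathcal{C}}

\title{The Contractibility Problem for Plane Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A reduced plane curve is contractible if a Cremona transformation maps
each of its components to a point. Criteria were known for irreducible
curves and for special reducible ones. We give a criterion for all
reduced complex plane curves: the matrix of degrees and multiplicities
of the components can be brought to degree zero by arithmetic quadratic
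transformations. A linear bound on the intermediate degrees turns this
into a finite test. Hence contractibility is decidable and invariant
under equisingular deformation, and for line arrangements it depends
only on the intersection lattice.
\end{abstract}

\section*{Introduction}

A reduced plane curve is contractible if a Cremona transformation maps
each of its components to a point. The contractibility problem asks for
necessary and sufficient conditions. It goes back to Castelnuovo and
Enriques \cite{CE}, who stated in 1900 that a curve is contractible iff
all its adjoint systems are empty. This is true for irreducible curves,
where two adjoint systems suffice \cite{KuMu}, but false for reducible
ones; see \cite{CC1} for examples and for the history.

For reducible curves, the problem has been solved in special cases.
Iitaka treated curves with two components (see \cite{CC2}). Calabri and
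Ciliberto treated unions of at least 12 lines \cite{CC1} and connected
divisors of log Kodaira dimension $-\infty$ on rational surfaces, and
they obtained partial results for disconnected divisors \cite{CC2}. They
ask whether log Kodaira dimension $-\infty$ always suffices. We know of
no earlier criterion or decision procedure that covers all curves.

Two things obstruct the classical method of lowering the degree by
quadratic transformations. A transformation that exists numerically need
not exist geometrically, because its base points may be collinear or
infinitely near. And a component that has been contracted may reappear
at a later step, so that the process may run in circles.

In this paper, we solve the contractibility problem for all reduced
complex plane curves, and for all curves on rational surfaces. We record
the degrees and multiplicities of the components in an integer matrix,
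called the type, and we let quadratic transformations act on types
formally. We prove that a curve is contractible iff its type can be
transformed into one where all components have degree zero. The position
of the singular points plays no role. Moreover, for a curve of degree
$\delta\ge3$, the question is settled by a search among the finitely
many types whose degrees are at most $12\delta$ in absolute value
(Theorem~\ref{thm:fin}). This is an analogue for curves of Hudson's test
for homaloidal nets (see \cite{BC}). It neither uses nor answers the
question on the Kodaira dimension.

It follows that contractibility is decidable, that it is a combinatorial
property of line arrangements, and that the degree of a contracting
transformation has a computable bound in terms of $\delta$. It also
follows that contractibility is both open and closed in equisingular
families. By contrast, Mella \cite{Mella} showed that being Cremona
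equivalent to a plane is neither open nor closed among surfaces in
$\PP^3$ of negative log Kodaira dimension.

\section{Contractibility}

We work over $\C$. Unless we say otherwise, a surface is nonsingular,
projective and rational. A {\em pair} $(S,D)$ consists of a surface $S$
and a nonsingular curve $D=D_1+\dots+D_k$ on it. The irreducible
components $D_i$ are therefore disjoint. The pair is {\em contractible}
if there is a birational map $S\dashrightarrow\PP^2$ that maps each
$D_i$ to a point.

This property depends only on the valuations of $\C(S)$ defined by the
$D_i$. So we may blow up points and replace $D$ by its strict transform.
In the same way, every reduced curve on a surface gives rise to a pair,
and a plane curve is contractible iff this pair is.

All contractions in this paper come from the following lemma, which is
close to the de Jonqui\`eres constructions in \cite{CC2}.

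\begin{lemma} \label{lem:co}
Let $(S,D)$ be a pair with $\C(S)=\C(t,x)$. Assume that every component
of $D$ on which $t$ is not constant defines one of the two places $x=0$,
$x=\infty$ of $\C(t,x)$ over $\C(t)$. Then $(S,D)$ is contractible.
\end{lemma}

\begin{proof}
Let $v_i$ be the valuation of $D_i$. After a M\"obius transformation of
$t$, each $v_i$ that is nontrivial on $\C(t)$ satisfies $v_i(t-c_i)>0$
for some $c_i\in\C$. Set $y:=x\prod(t-c_i)^N$, where the product runs
over these $i$ and $N$ is large. Then $v_i(y)>0$ for these $i$, and
$v_i(y)=\pm1$ for the others. So $\C(S)=\C(y,t)$, and every $v_i$ is
nontrivial on $\C(y)$.

Now repeat the construction with $(y,t)$ in place of $(t,x)$. We get
generators $y',z$ of $\C(S)$ and constants $c_i'$ such that
$v_i(y'-c_i')>0$ and $v_i(z)>0$ for all $i$. The birational map
$(1{:}y'{:}z)$ sends $D_i$ to the point $(1{:}c_i'{:}0)$.
\end{proof}

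\begin{example} \label{ex:fib}
Assume that some birational model of $S$ has a $\PP^1$-fibration for
which at most two of the $D_i$ are horizontal, and that these are
sections. Then the lemma applies. The other components may lie in fibers
or be exceptional over the model. In particular, a curve that can be
contracted on any nonsingular model can be contracted on $\PP^2$, so our
definition agrees with the one in \cite{CC2}.
\end{example}

\section{Preliminaries}

We fix notation and quote three standard theorems. After that, we
introduce formally nef classes, which will replace nef classes whenever
we have only numerical information.

\begin{itemize}
\item $K$ or $K_S$ is the canonical class, $\rho(S)$ is the Picard
number, and $AB$ is the intersection product. For a class $G$, we have
$\chi(G)=1+(G^2-KG)/2$.
\item A class is pseudo-effective iff it is nonnegative on all ample
classes. If a pseudo-effective class $L$ is negative on an irreducible
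curve $R$, then $R^2<0$ and $L-\epsilon R$ is pseudo-effective for small
$\epsilon>0$, by Zariski decomposition.
\item For an irreducible curve $R$, we have $h^0(K+R)=p_a(R)$.
\item If $B$ has simple normal crossings, then
$\Theta_{S,B}:=T_S(-\log B)$ is the sheaf of vector fields tangent to
$B$. The normal bundle of a nonsingular curve $R$ is $N_R$.
\item A {\em marking} of $S$ is a sequence of $n\ge3$ blowups
$S\to\PP^2$. Every surface has one after some blowups. It gives a basis
$H,E_1,\dots,E_n$ of $\Pic(S)$, consisting of the pullbacks of a line and
of the exceptional curves. We have $K=-3H+\sum E_j$.
\item The Weyl group $W$ is generated by the reflections
$G\mapsto G+(G\alpha)\alpha$ for $\alpha=H-E_1-E_2-E_3$ and
$\alpha=E_j-E_{j+1}$. It preserves $K$ and the intersection product.
\item The chamber $\Ch$ is the set of real classes $aH-\sum m_jE_j$ with
$m_1\ge\dots\ge m_n$ and $a\ge m_1+m_2+m_3$.
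\end{itemize}

The first theorem is the minimal model program for $K+D$, together with
the classification of log terminal surface singularities
\cite[Chapters~3 and~4]{KM}.

\begin{theorem} \label{thm:mmp}
Let $(S,D)$ be a pair such that $K+D$ is not pseudo-effective. Then there
is a birational morphism $f:S\to X$ onto a normal $\mathbb{Q}$-factorial
projective surface such that the following hold for $\Delta:=f_\ast D$.
\\
a) $K_S+D=f^\ast(K_X+\Delta)+N$, where $N$ is an effective
$\mathbb{Q}$-divisor whose support is the whole exceptional locus. \\
b) Either $X$ has a $\PP^1$-fibration whose general fiber has
intersection number at most~1 with $\Delta$, or $\rho(X)=1$ and
$-(K_X+\Delta)$ is ample. \\
c) $(X,\Delta)$ is purely log terminal. In particular, let $g:Y\to X$ be
the minimal resolution, and let $B$ be the sum of its exceptional curves
$B_i$ and the strict transform of $\Delta$. Then $B$ has simple normal
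crossings, the $B_i$ are rational with $K_YB_i\ge0$, and
\[ K_Y+B=g^\ast(K_X+\Delta)+\sum a_iB_i,\qquad 0<a_i\le1 . \]
\end{theorem}

The second is due to Miyaoka; see \cite[Chapter~7]{Brunella}.

\begin{theorem} \label{thm:miy}
A foliation on a nonsingular projective surface whose canonical class is
not pseudo-effective is birational to a $\PP^1$-fibration.
\end{theorem}

The third describes the Tits cone of a Coxeter group
\cite[Chapter~V, \S4.6]{Bourbaki}.

\begin{theorem} \label{thm:tits}
The union of the chambers $w\Ch$, $w\in W$, is convex, and every segment
in it is covered by finitely many chambers. Every orbit of $W$ meets
$\Ch$ at most once. The stabilizer of a point of $\Ch$ is generated by
the generating reflections that fix it.
\end{theorem}

We call a real class $y$ {\em formally nef} if $yG\ge0$ for every
effective class $G$ with $\chi(G)\ge1$. Nef classes are formally nef. A
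formally nef class is nonnegative on $(-1)$-curves and their pullbacks.
It is also nonnegative on large multiples of ample classes, and
therefore on all nef classes.

\begin{lemma} \label{lem:fn}
a) Let $S_1$ and $S_2$ be obtained from a surface $Z$ by $r$ successive
blowups each. Identify both Picard groups with
$\Pic(Z)\oplus\bigoplus_{j=1}^r\mathbb{Z}E_j$. Then $S_1$ and $S_2$ have
the same formally nef classes. \\
b) On a marked surface, $W$ preserves the set of formally nef classes.
\end{lemma}

\begin{proof}
All $r$-fold blowups of $Z$ are fibers of one smooth projective family
with connected base, obtained by repeatedly blowing up the diagonal.
Every class extends to a line bundle on the family. Let $\chi(G)\ge1$. On
each fiber, one of $G$ and $K-G$ is effective by Riemann-Roch. They are
not both effective, because $K$ is not. Both conditions are closed on
the base, so $G$ is effective on all fibers or on none. This proves (a).

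By (a), we may assume in (b) that the surface is the blowup of $n$
general points. Then each generator of $W$ takes the given basis to the
basis of another marking, obtained by a quadratic transformation or by
exchanging two points. By (a), the formally nef classes have the same
coordinates in both bases.
\end{proof}

\begin{lemma} \label{lem:pe}
Let $y$ be formally nef, and let $\Delta$ be an effective real divisor
such that $y$ is nonnegative on each of its components. If $K+\Delta$ is
pseudo-effective, then $y(K+\Delta)\ge0$.
\end{lemma}

\begin{proof}
We use induction on $\rho(S)$. Decreasing $\Delta$ does not increase
$y(K+\Delta)$. So we may assume that $\Delta$ is minimal among the
effective divisors for which $K+\Delta$ is pseudo-effective. If
$K+\Delta$ is nef, then we are done. Otherwise there is an irreducible
curve $R$ with $c:=-(K+\Delta)R>0$. Then $R^2<0$, and $R$ is not a
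component of $\Delta$ by minimality. Hence $KR<0$, and $R$ is a
$(-1)$-curve. In particular, $yR\ge0$.

Let $\sigma:S\to S'$ be the contraction of $R$. The class
$\sigma_\ast y$ is formally nef, because $\sigma^\ast$ preserves
effectivity and $\chi$. It is nonnegative on the components of
$\sigma_\ast\Delta$, because their pullbacks consist of $R$ and
components of $\Delta$. By induction,
\[ y(K+\Delta)=(\sigma_\ast y)(K_{S'}+\sigma_\ast\Delta)+c\,yR\ge0 .
\qedhere \]
\end{proof}

\section{Types and Moves}

We now attach a matrix to a marked pair, and we show that contractibility
imposes a condition on this matrix. The converse takes up the two
sections that follow.

Let $(S,D)$ be a pair with a marking, and write
$D_i=d_iH-\sum_j\mu_{ij}E_j$. The {\em type} of the pair consists of the
degree vector $d=(d_i)\in\mathbb{Z}^k$ and the columns
$\mu_j=(\mu_{ij})\in\mathbb{Z}^k$. For a plane curve, the entries are the
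degrees of the components and their multiplicities at the singular
points, including the infinitely near ones.

A column is {\em trivial} if it is zero or a standard basis vector $e_i$.
Blowing up one more point appends a trivial column, and every trivial
column can be obtained in this way. We identify types that differ only
by trivial columns or by the order of the columns. With this convention,
the type of a plane curve does not depend on the resolution.

A {\em move} chooses three columns $\mu_a,\mu_b,\mu_c$, which may be newly
inserted trivial ones, and adds the vector
\[ d-\mu_a-\mu_b-\mu_c \]
to each of $d,\mu_a,\mu_b,\mu_c$. We allow negative entries, and we keep
all rows, including those of degree zero. We use the word type for any
integer matrix obtained in this way.

A move applies the reflection in $H-E_a-E_b-E_c$ to all rows. In a
sequence of moves, we may insert all necessary trivial columns at the
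start and never delete any. So a sequence of moves amounts to some
further blowups of $S$, followed by an element of $W$. If $g_i$ is the
genus of $D_i$, then all types obtained by moves satisfy
\begin{equation} \label{eq:rel}
\sum_j\mu_{ij}(\mu_{ij}-1)=(d_i-1)(d_i-2)-2g_i,\qquad
\sum_j\mu_{ij}\mu_{lj}=d_id_l\quad(i\ne l).
\end{equation}

A type is {\em ruled} if it has a column $\mu$, possibly trivial, such
that $d-\mu$ is zero, or $e_i$, or $e_i+e_l$ with $i\ne l$. A type with
$d=0$ is ruled.

\begin{example}
Five general lines have $d=(1,1,1,1,1)$ and the ten columns $e_i+e_l$.
The move at $e_1+e_2$, $e_3+e_4$, $e_1+e_5$ changes the degree vector to
$d=(0,1,1,1,1)$ and leaves the column $\mu=e_2+e_3$ untouched. The new
type is ruled, since $d-\mu=e_4+e_5$. On the other hand, the move at
$e_1+e_2$, $e_1+e_3$, $e_1+e_4$ gives the first line the degree $-1$. No
quadratic transformation realizes it.
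\end{example}

\begin{theorem} \label{thm:nec}
If a marked pair is contractible, then its type can be transformed by
moves into a type with $d=0$.
\end{theorem}

\begin{proof}
After some blowups, the contraction is a birational morphism
$S\to\PP^2$. Let $M$ be the pullback of a line. It is nef, with $M^2=1$,
$KM=-3$ and $MD_i=0$ for all $i$. It suffices to find $w\in W$ with
$wM=H$, because then every $wD_i$ has degree zero.

This is Noether's classical argument. By Lemma~\ref{lem:fn}, every class
$aH-\sum m_jE_j$ in the orbit of $M$ has $a\ge0$ and $m_j\ge0$. Choose one
with minimal $a$ and decreasing $m_j$. It lies in $\Ch$. From
$\sum m_j=3a-3$, we get
\[ a^2-1=\sum m_j^2\le m_1(m_1-m_3)+m_2(m_2-m_3)+m_3(3a-3)
\le a^2-3m_3 . \]
Hence $m_3=0$ and $3a-3=m_1+m_2\le a$. So the class is $H$.
\end{proof}

\section{The Rigid Model}

The aim of this section is a dichotomy. If $K+D$ is not
pseudo-effective, then either the pair is contractible, or it can be
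blown down to a pair without infinitesimal deformations.

The tool is the cohomology of $\Theta_{S,B}$. Its behaviour under blowups
is known from \cite{FZ}, and it is used to count moduli of del Pezzo
surfaces of rank one in \cite{PP}. For log del Pezzo surfaces, vanishing
theorems like the following appear in \cite{KMc,HP}. We need a version
in which $-K$ does not have to be big.

\begin{lemma} \label{lem:h2}
Let $B$ be a simple normal crossing curve on a surface $S$. If $2K+B$ is
not pseudo-effective, then $H^2(S,\Theta_{S,B})=0$.
\end{lemma}

\begin{proof}
Otherwise, Serre duality gives a nonzero section $\omega$ of
$\Omega^1_S(\log B)\otimes K$. This sheaf is contained in
$T_S\otimes\mathcal{O}(2K+B)$. So the kernel of $\omega$ is a foliation
whose canonical class is $2K+B$ minus an effective divisor. By
Theorem~\ref{thm:miy}, there is a sequence of blowups $\tau:\hat S\to S$
such that the foliation becomes a $\PP^1$-fibration. The curve
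$\hat B:=\tau^{-1}(B)_{\mathrm{red}}$ has simple normal crossings, and
$\tau^\ast\omega$ is a section of
$\Omega^1_{\hat S}(\log\hat B)\otimes\tau^\ast K_S$.

A general fiber $F$ is transversal to $\hat B$, and we have the exact
sequence
\[ 0\to N_F^\vee\to\Omega^1_{\hat S}(\log\hat B)|_F\to
\Omega^1_F(\log(\hat B\cap F))\to0 . \]
Since $\tau^\ast\omega$ vanishes on the tangents of $F$, it restricts to a
nonzero section of $N_F^\vee\otimes\tau^\ast K_S$. But this line bundle
has degree $(\tau^\ast K_S)F\le K_{\hat S}F=-2$.
\end{proof}

\begin{lemma} \label{lem:vf}
Let $(S,D)$ be a pair, and let $S\to Y$ be a birational morphism onto a
surface. Assume that the image $B$ of the divisor $D$ has simple normal
crossings and that $H^0(Y,\Theta_{Y,B})\ne0$. Then $(S,D)$ is
contractible.
\end{lemma}

\begin{proof}
Since $Y$ is rational, the identity component of the automorphism group
of $(Y,B)$ is a linear algebraic group. It has positive dimension, so it
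contains a subgroup $G$ isomorphic to $\mathbb{G}_a$ or $\mathbb{G}_m$. By
Rosenlicht's cross section theorem \cite{Ros} and L\"uroth's theorem, we
can write $\C(Y)=\C(t,x)$, where $t$ is invariant and $G$ acts by
$x\mapsto x+\lambda$ or by $x\mapsto\lambda x$. A place over $\C(t)$ that
is fixed by $G$ is $x=0$ or $x=\infty$.

Let $D_i$ be a component on which $t$ is not constant. By
Lemma~\ref{lem:co}, it suffices to show that $G$ fixes its valuation.
This is clear if $D_i$ is a component of $B$. Otherwise $D_i$ is
exceptional over $Y$. There are only finitely many exceptional divisors
over $Y$ on which $t$ is not constant, because they all appear on a
resolution of the map $t:Y\dashrightarrow\PP^1$. The group $G$ permutes
them. Being divisible, it fixes each of them.
\end{proof}

\begin{theorem} \label{thm:rig}
Let $(S,D)$ be a pair that is not contractible, and assume that $K+D$ is
not pseudo-effective. Then there is a birational morphism $S\to Z$ onto a
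surface such that the image $D_Z$ of the divisor $D$ is nonsingular and
$H^1(Z,\Theta_{Z,D_Z})=0$.
\end{theorem}

\begin{proof}
All $D_i$ are rational, because $K+D_i$ is not effective. We use the
notation of Theorem~\ref{thm:mmp}. The fibration in (b) is excluded by
Example~\ref{ex:fib}. Hence $\rho(X)=1$, and both $-(K_X+\Delta)$ and
$-K_X$ are ample. The morphism $f$ factors through $Y$.

Claim 1: the image of $D$ on $Y$ is $B$. It is clearly contained in $B$.
If some $B_i$ did not come from $D$, then comparing (a) and (c) would
show that its coefficient in $N$ is $a_i-1\le0$. This contradicts (a).

Claim 2: $\chi(\Theta_{Y,B})\ge0$. Let $b$ be the number of components of
$B$. Then $b\ge\rho(Y)-1$. Riemann-Roch gives $\chi(T_Y)=2K_Y^2-10$, and
the normal bundle of a component $R$ of $B$ has Euler characteristic
$-K_YR-1$. With $K_Y^2=10-\rho(Y)$, we obtain
\begin{equation} \label{eq:chi}
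\chi(\Theta_{Y,B})=K_Y(K_Y+B)+b-\rho(Y) .
\end{equation}
By (c), the integer
\[ K_Y(K_Y+B)=K_X(K_X+\Delta)+\sum a_iK_YB_i \]
is positive. The claim follows.

Claim 3: $H^1(Y,\Theta_{Y,B})=0$. The class $2K_Y+B$ is not
pseudo-effective, because its image $2K_X+\Delta$ is anti-ample. So $H^2$
vanishes by Lemma~\ref{lem:h2}. By Lemma~\ref{lem:vf}, $H^0$ vanishes
too. Now use Claim~2.

It remains to separate the components of $B$. Let $p$ be a node of $B$.
The two components through $p$ are disjoint on $S$, so $S\to Y$ factors
through the blowup $\sigma:Y'\to Y$ of $p$. Let $E$ be the exceptional
curve and $B'$ the strict transform of $B$. The image of $D$ on $Y'$ is
$B'+E$ or $B'$. We have $\Theta_{Y',B'+E}=\sigma^\ast\Theta_{Y,B}$, and
there is an exact sequence
\[ 0\to\Theta_{Y',B'+E}\to\Theta_{Y',B'}\to\mathcal{O}_E(-1)\to0 . \]
In both cases, $H^1$ still vanishes. We repeat this step as long as there
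are nodes. The process ends, because the Picard number is bounded by
$\rho(S)$.
\end{proof}

\begin{remark}
The proof shows that $\chi(\Theta_{Y,B})=0$. By \eqref{eq:chi}, this
forces $b=\rho(Y)-1$, hence $\Delta=0$ and $b=8+K_YB\ge8$. So a pair with
at most seven components is contractible as soon as $K+D$ is not
pseudo-effective.
\end{remark}

\section{The Numerical Criterion}

A ruled type provides a class that looks like the fiber of a
$\PP^1$-fibration, but this class need not be nef. The idea is to blow
down to the rigid model and to blow up again at very general points.
Because the model is rigid, moving these points accounts for all
deformations, and this removes every curve that obstructs nefness.

A {\em ruling class} of a pair $(S,D)$ is a formally nef class
$F\in\Pic(S)$ such that
\[ F^2=0,\qquad KF=-2,\qquad FD_i\in\{0,1\}\ \text{ for all } i,\qquad
FD\le2, \]
and such that $D_i$ is rational whenever $FD_i=1$.

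\begin{lemma} \label{lem:rc}
If the type of a marked pair can be transformed by moves into a ruled
type, then the pair has a ruling class after some blowups.
\end{lemma}

\begin{proof}
After some blowups, there is $w\in W$ such that the type with rows $wD_i$
is ruled with respect to its first column. Set $F:=w^{-1}(H-E_1)$. This
class is formally nef by Lemma~\ref{lem:fn}, and it has the required
intersection numbers. If $FD_i=1$, then the row $wD_i$ has
$\mu_{i1}=d_i-1$. So \eqref{eq:rel} gives
$2g_i=-\sum_{j\ge2}\mu_{ij}(\mu_{ij}-1)\le0$.
\end{proof}

\begin{lemma} \label{lem:np}
If $(S,D)$ has a ruling class $F$, then $K+D$ is not pseudo-effective.
\end{lemma}

\begin{proof}
If $FD\le1$, then $F(K+D)<0$, and Lemma~\ref{lem:pe} applies. Otherwise
$F(K+D)=0$, and there is a rational component $D_i$ with $FD_i=1$. We have
$(K+D)D_i=-2$. If $K+D$ were pseudo-effective, then so would be
$K+D-\epsilon D_i$ for small $\epsilon>0$. But $F$ is negative on this
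class, contrary to Lemma~\ref{lem:pe}.
\end{proof}

\begin{lemma} \label{lem:bl}
Let $(S,D)$ be a pair, let $\tau:\hat S\to S$ be the blowup of distinct
points $p_j$, and let $\hat D$ be the strict transform of $D$. Set
$V_j:=T_{p_j}D$ if $p_j\in D$, and $V_j:=T_{p_j}S$ otherwise. Then
$R^1\tau_\ast\Theta_{\hat S,\hat D}=0$, and there is an exact sequence
\[ 0\to\tau_\ast\Theta_{\hat S,\hat D}\to\Theta_{S,D}\to
\bigoplus_jV_j\to0 . \]
\end{lemma}

\begin{proof}
For $D=0$, this is standard: $R^1\tau_\ast T_{\hat S}=0$, and a vector
field lifts iff it vanishes at the $p_j$. In general, apply $\tau_\ast$ to
\[ 0\to\Theta_{\hat S,\hat D}\to T_{\hat S}\to N_{\hat D}\to0 . \]
The sheaf $\tau_\ast N_{\hat D}$ consists of the sections of $N_D$ that
vanish at the $p_j$ on $D$. So
$\tau_\ast T_{\hat S}\to\tau_\ast N_{\hat D}$ is surjective, and both
assertions follow.
\end{proof}

\begin{lemma} \label{lem:sur}
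Let $(S,D)$ be a pair, and let $R$ be a nonsingular irreducible curve not
contained in $D$. If $2K+D+R$ is not pseudo-effective, then the natural
map $H^1(S,\Theta_{S,D})\to H^1(R,N_R)$ is surjective.
\end{lemma}

\begin{proof}
We use induction on $DR$. If $DR=0$, then the sequence
\[ 0\to\Theta_{S,D+R}\to\Theta_{S,D}\to N_R\to0 \]
is exact, and the assertion follows from Lemma~\ref{lem:h2}.

Otherwise let $\tau:\hat S\to S$ be the blowup of a point $p\in D\cap R$.
The strict transforms satisfy $\hat D\hat R=DR-1$ and
$2K_{\hat S}+\hat D+\hat R=\tau^\ast(2K_S+D+R)$. By induction and
Lemma~\ref{lem:bl}, the map
\[ H^1(S,\tau_\ast\Theta_{\hat S,\hat D})
=H^1(\hat S,\Theta_{\hat S,\hat D})\to
H^1(\hat R,N_{\hat R})=H^1(R,N_R(-p)) \]
is surjective. So is its composition with
$H^1(R,N_R(-p))\to H^1(R,N_R)$. This composition factors through
$H^1(S,\Theta_{S,D})$, by the inclusion
$\tau_\ast\Theta_{\hat S,\hat D}\subset\Theta_{S,D}$.
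\end{proof}

\begin{theorem} \label{thm:suf}
A pair with a ruling class is contractible.
\end{theorem}

\begin{proof}
Let $F$ be a ruling class of $(S,D)$, and assume that the pair is not
contractible. By Lemma~\ref{lem:np}, we have a morphism $S\to Z$ as in
Theorem~\ref{thm:rig}. Write it as a sequence of $r$ blowups. Let $P_j$ be
the component of $D_Z$ whose strict transform contains the $j$-th center,
and let $P_j:=Z$ if there is no such component. Let $\Sigma\subset Z$ be
the finite set of points to which components of $D$ are contracted.

Let $U\subset P_1\times\dots\times P_r$ be the dense open set of all
$u=(p_1,\dots,p_r)$ such that the $p_j$ are distinct, lie outside
$\Sigma$, and lie outside $D_Z$ if $P_j=Z$. Let $S_u$ be the blowup of $Z$
at these points, and let $D_u$ be the strict transform of $D_Z$. Under
the identification in Lemma~\ref{lem:fn}(a), the components of $D_u$ have
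the same classes as the corresponding components of $D$. Hence $F$ is a
ruling class of $(S_u,D_u)$.

We fix $u$ very general, so that $h^0(S_u,G)$ takes its minimal value on
$U$ for each of the countably many classes $G$.

Claim 1: for every nonsingular irreducible curve $R\subset S_u$, the map
$H^1(\Theta_{S_u,D_u})\to H^1(N_R)$ is zero. To see this, consider the
Kodaira-Spencer map of our family of pairs,
\[ T_uU=\bigoplus_jV_j\to H^1(S_u,\Theta_{S_u,D_u}) . \]
A motion of $p_j$ is induced near $p_j$ by a local section of
$\Theta_{Z,D_Z}$ with the given value at $p_j$. So this map is, up to sign,
the connecting homomorphism of the sequence in Lemma~\ref{lem:bl}. It is
surjective, because $H^1(Z,\Theta_{Z,D_Z})=0$. By the choice of $u$ and
Grauert's theorem, $R$ extends to a family of curves over a neighborhood
of $u$. Hence every Kodaira-Spencer class maps to zero in $H^1(N_R)$.

Claim 2: $F$ is nef on $S_u$. Assume that it is not. By
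Lemma~\ref{lem:np}, there is an ample class $A$ with $A(K+D_u)<0$. Let $x$
be the last nef class on the segment from $A$ to $F$. Then $x\ne A,F$.
From $AF\ge0$ and $F(K+D_u)\le0$, we get
\[ x^2>0,\qquad xK\le x(K+D_u)<0 . \]
Since $x$ is not ample, the Nakai criterion for real classes
\cite[Theorem~2.3.18]{Laz} gives an irreducible curve $R$ with $xR=0$.
Then $FR<0$. So $R$ is neither a component of $D_u$ nor a $(-1)$-curve.

We have $R^2<0$ by the Hodge index theorem. Moreover, $K+R$ is not
effective, because $x(K+R)<0$. Hence $R$ is a nonsingular rational curve
with $R^2\le-2$, and $H^1(N_R)\ne0$. On the other hand,
$x(2K+D_u+R)<0$. So Lemma~\ref{lem:sur} applies, and it contradicts
Claim~1.

Claim 3: $|F|$ defines a $\PP^1$-fibration of $S_u$. Indeed, $K-F$ is not
effective because $F(K-F)<0$, so $\dim|F|\ge1$ by Riemann-Roch. The
moving part of $|F|$ is nef and orthogonal to $F$. By the Hodge index
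theorem, it equals $cF$ with $0<c\le1$. The number $(cF)^2+K(cF)=-2c$ is
even, so $c=1$. Since $F^2=0$ and $KF=-2$, the claim follows.

At most two components of $D_u$ are horizontal for this fibration, and
they are sections. The other components of $D$ are exceptional over
$S_u$, because we did not blow up any point of $\Sigma$. By
Example~\ref{ex:fib}, the pair $(S,D)$ is contractible, contrary to our
assumption.
\end{proof}

\begin{remark}
The theorem does not say that the given moves can be carried out on the
given curve. The contraction that it produces may have different
numerical characters.
\end{remark}

\section{The Degree Bound}

To get a finite test, we must bound the types that occur between the
given one and a ruled one. We choose the moves by following a straight
line in $\Pic(S)\otimes\mathbb{R}$, and we bound the degree of a class
$G$ by testing its adjoint classes $G+tK$ against the points of this line.
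Degree bounds with respect to the chamber $\Ch$ have been used for
configurations of symplectic surfaces, under other hypotheses, by Chen
\cite{Chen}.

We call a real class $x=aH-\sum m_jE_j$ {\em admissible} if $x\in\Ch$,
$m_n\ge0$, $a-m_1\ge1$ and $Kx=-3$. In this case,
\begin{equation} \label{eq:three}
0\le\nu_j\le e\ \text{ for all } j,\quad\sum\nu_j\le3e
\quad\Longrightarrow\quad
\sum\nu_jm_j\le e(m_1+m_2+m_3)\le ea .
\end{equation}
In the next two lemmas, $d$ and $\mu_j$ are the entries of a single row.

\begin{lemma} \label{lem:sz}
Let $x$ be admissible, and let $G=dH-\sum\mu_jE_j$ be an integral class
such that
\begin{equation} \label{eq:gen}
\sum\mu_j(\mu_j-1)\le(d-1)(d-2)+2 \quad\text{and}\quad \mu_1\ne d-1 .
\end{equation}
If $d\ge14$, then $xG\ge d/6$.
\end{lemma}

\begin{proof}
Set $r:=d-\max\mu_j$. By \eqref{eq:gen}, we have $r\ge1$.

First assume that $r=1$. The maximum is attained at an index $j\ge2$,
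where $m_j\le a/2$. All other $\mu_j$ are at most~1, except that one of
them may be~2. Since $\sum m_j\le3a$ and $a\ge1$, we get
\[ xG\ge ad-(d-2)\frac a2-m_1-\sum m_j\ge a\Big(\frac d2-3\Big)\ge\frac d6 . \]

Now let $r\ge2$. Sorting the $\mu_j$ in decreasing order does not
increase $xG$, so we may assume that $\mu_1=d-r$. For an integer $s\ge1$,
set
\[ t:=\frac{s+1}2,\qquad e:=d-3t,\qquad \nu_j:=\max(\mu_j-t,0) . \]
Since $(\mu_j-s)(\mu_j-s-1)\ge0$, we have
$\nu_j\le\mu_j(\mu_j-1)/(2s)$. Moreover,
\begin{equation} \label{eq:adj}
xG=3t+x(G+tK)\ge3t+ea-\sum\nu_jm_j .
\end{equation}
Let $t_0:=\lfloor(d+4)/6\rfloor\ge3$. We distinguish two cases.

Case 1: $r\ge2t_0$. We take $t=t_0$. Then $\nu_j\le e$ for all $j$. The
number $u:=d-6t$ lies between $-4$ and $1$, so
\[ \sum\nu_j\le\frac{(d-1)(d-2)+2}{4t-2}
=3e+\frac{(u+1)(u+2)+2}{4t-2}\le3e+\frac8{10} . \]
As the $\nu_j$ are integers, $\sum\nu_j\le3e$. By \eqref{eq:three} and
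\eqref{eq:adj}, we get $xG\ge3t_0\ge(d-1)/2\ge d/6$.

Case 2: $r<2t_0$. Then $r\le(d+1)/3\le2d/5$. We take $s=r-1$, so that
$t=r/2$ and $\nu_1=e$. By \eqref{eq:gen},
\[ \sum_{j\ge2}\mu_j(\mu_j-1)\le(r-1)(2d-r-2)+2\le2rd . \]
The first inequality gives $\sum_{j\ge2}\nu_j\le d-r/2\le2e$. So
\eqref{eq:three} and \eqref{eq:adj} give $xG\ge3r/2$, which suffices if
$r\ge d/9$.

If $r<d/9$, then $\nu_j^2\le\mu_j(\mu_j-1)\le2rd<d^2/4$ for $j\ge2$.
Together with $\sum_{j\ge2}\nu_j\le d$, this implies
\[ \sum_{j\ge2}\nu_jm_j\le\frac d2(m_2+m_3)\le\frac d2(a-m_1) . \]
By \eqref{eq:adj}, we get $xG\ge(e-d/2)(a-m_1)\ge(d-3r)/2\ge d/6$.
\end{proof}

\begin{lemma} \label{lem:abs}
Let $x$ be admissible, and let $G$ be an integral class satisfying
\eqref{eq:gen}. If $0\le xG\le h$ and $h\ge3$, then $|d|\le6h$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:sz} gives $d\le\max(13,6h)=6h$. The class $-K-G$ has degree
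$3-d$ and multiplicities $1-\mu_j$, so it also satisfies \eqref{eq:gen}.
Since $x(-K-G)\le3$, Lemma~\ref{lem:sz} gives $3-d\le18$.
\end{proof}

\begin{theorem} \label{thm:bd}
Let $(S,D)$ be a contractible marked pair, and let $h:=\max(3,HD)$. Then
its type can be transformed into a ruled type by a sequence of moves in
which every type except the last satisfies $|d_i|\le12h$ for all $i$.
\end{theorem}

\begin{proof}
All $D_i$ are rational, since they can be contracted to nonsingular
points. By the proof of Theorem~\ref{thm:nec}, we may assume that there is
a class $M$ in the orbit of $H$ with $MD_i=0$ for all $i$. Let $I$ be the
segment from $H$ to $M$. Call $w\in W$ {\em good} if $wI$ meets $\Ch$.

Claim 1: there is a sequence of good elements $1=w_0,w_1,\dots,w_N$ such
that each $w_{j+1}w_j^{-1}$ is a generating reflection and $w_NM=H$. We
use Theorem~\ref{thm:tits}. The segment $I$ is covered by finitely many
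closed intervals of the form $I\cap w^{-1}\Ch$, among which we include
the one for $w=1$. Assume that the intervals of $w$ and $w'$ share a point
$z$. Then $wz=w'z$, and $w'w^{-1}$ is a product of generators that fix
this point. So $w$ and $w'$ are joined by a sequence of good elements.
Since $I$ is connected, we reach an element $w_N$ with $w_NM\in\Ch$.
Because $H\in\Ch$, it follows that $w_NM=H$.

The types with rows $w_jD_1,\dots,w_jD_k$ arise from one another by moves
and permutations of columns. The last one has $d=0$, so it is ruled. We
stop at the first ruled one. The theorem then follows from the next
claim.

Claim 2: if $w$ is good, then the type with rows $G_i:=wD_i$ is ruled or
satisfies $|d_i|\le12h$ for all $i$. Choose $z\in I$ such that $x:=wz$
lies in $\Ch$. Every class in the orbit of $H$ is formally nef, so it is
nonnegative on the $E_j$ and on $H-E_1$. Its product with $H-E_1$ is a
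nonzero integer, by the Hodge index theorem. As $x$ is a convex
combination of two such classes, it is admissible. Moreover,
$0\le xG_i=zD_i\le HD_i$.

Let $G$ be a row or the sum of two different rows. Then $0\le xG\le h$,
and $G$ satisfies the inequality in \eqref{eq:gen}, by \eqref{eq:rel}.
Setting $r_i:=d_i-\mu_{i1}$, we obtain from Lemma~\ref{lem:abs} that
\[ r_i\ne1\ \Longrightarrow\ |d_i|\le6h,\qquad
r_i+r_l\ne1\ \Longrightarrow\ |d_i+d_l|\le6h\quad(i\ne l) . \]
Now assume, say, that $|d_1|>12h$. Then $r_1=1$. If $i\ne1$ and
$r_i\ne0$, then $|d_1+d_i|\le6h$, hence $|d_i|>6h$, hence $r_i=1$. If
there were two such indices $i$ and $l$, then
\[ 2|d_1|\le|d_1+d_i|+|d_1+d_l|+|d_i+d_l|\le18h , \]
which is false. So the type is ruled.
\end{proof}

Theorems~\ref{thm:nec}, \ref{thm:suf} and \ref{thm:bd}, together with
Lemma~\ref{lem:rc}, give our main result.

\begin{theorem} \label{thm:fin}
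Let $(S,D)$ be a marked pair, for instance the resolution of a reduced
plane curve. Let $T$ be its type, and let $h:=\max(3,HD)$. The following
are equivalent. \\
a) The pair is contractible. \\
b) $T$ can be transformed by moves into a type with $d=0$. \\
c) $T$ can be transformed by moves into a ruled type. \\
d) All components of $D$ are rational, and $T$ can be transformed into a
ruled type by a sequence of moves in which every type except the last
satisfies $|d_i|\le12h$ for all $i$.
\end{theorem}

\begin{corollary} \label{cor:def}
Two plane curves of the same type are both contractible or both not
contractible. In particular, the contractibility of a union of lines
depends only on its intersection lattice. Contractibility is constant in
every smooth projective family of pairs over a connected base.
\end{corollary}

\begin{proof}
The first assertion is immediate. The type of a union of lines is the
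incidence matrix of the lines and their intersection points. In a
family, we may blow up local sections so that a given fiber has a
marking. The marking extends to the nearby fibers, because $(-1)$-curves
are stable under deformation \cite{Kod} and $\PP^2$ is rigid. These
fibers have the same type, so contractibility is locally constant.
\end{proof}

\begin{corollary} \label{cor:alg}
There is an algorithm that decides, given the type of a reduced plane
curve of degree $\delta$, whether the curve is contractible. Its running
time is at most exponential in a polynomial in $\delta$.
\end{corollary}

\begin{proof}
We first check with \eqref{eq:rel} that all components are rational. Then
we list all types that can be reached by moves without leaving the range
$|d_i|\le12h$. We test whether one of them is ruled or is one move away
from a ruled type. This decides condition (d).

We have $k\le\delta\le h$. In the given range, the first equation in
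\eqref{eq:rel} bounds the entries by $O(h)$, and the number of columns
with an entry outside $\{0,1\}$ by $O(kh^2)$. Every other nontrivial
column has the entry~1 in two different rows. So the second equation
bounds the number of these columns by a polynomial in $h$. Hence the
number of types in the range is at most exponential in a polynomial in
$h$, and each of them admits only polynomially many moves.
\end{proof}

\begin{corollary}
There is a computable function $e$ such that every contractible plane
curve of degree $\delta$ is contracted by a Cremona transformation of
degree at most $e(\delta)$.
\end{corollary}

\begin{proof}
A reduced curve of degree $\delta$ is resolved by at most
$\binom{\delta}{2}$ blowups. So we can list finitely many matrices that
include all possible types. Having a resolution with a given matrix is a
first order condition on the coefficients of the curve. By
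Corollary~\ref{cor:alg}, we can therefore write down a formula that
defines the set $\Gamma$ of contractible curves of degree $\delta$. The
set $\Gamma_e$ of curves that are contracted by a transformation of
degree at most $e$ is also defined by an explicit formula.

The sets $\Gamma_e$ are constructible and increasing, and their union is
the constructible set $\Gamma$. Since $\C$ is uncountable,
$\Gamma_e=\Gamma$ for some $e$. We find this $e$ by testing
$e=1,2,\dots$ with quantifier elimination.
\end{proof}

\end{document}
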